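# Which coorientable branched surfaces carry laminations

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Throughout, B is a cooriented branched surface without boundary, with generic branch locus, in an oriented 3-manifold. This is the setting of Zannad's theorem. B need not be compact unless we say so. Gabai asked when a branched surface fully carries a lamination [Ga, Problem 2.1].

### Previous results

- Zannad [Za] proved that B fully carries a lamination if it has no *twisted curve*. This is a closed curve in the branch locus that has corners and passes from the lower branch curve to the upper one at each corner. He asked whether it suffices to exclude twisted *surfaces* of contact.
- Oertel and Świątkowski [OS] excluded surfaces of contact, and twisted ones of one sign. They obtained a pure contamination, but not a lamination.
- Li [Li] proved that laminar branched surfaces fully carry essential laminations. Agol and Li [AL] deduced an algorithm deciding whether a manifold contains an *essential* lamination.
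- Mosher proved that the carrying problem is undecidable for abstract branched surfaces (see [Ga]). Calegari [Ca] records the case of branched surfaces in 3-manifolds as open.
- Massoni [Ma] built foliations of closed manifolds from positive pairs of contact structures, when one is tight or the two are transverse. Zung [Zu] and Massoni–Zung [MZ] developed this into criteria for foliations transverse to pseudo-Anosov or nonwandering flows. These results do not treat an arbitrary prescribed B.

### New results

At a double point, the *sink quadrant* is the one into which both branch directions point. The double point is *ascending* if the oriented boundary of this quadrant passes from the lower branch curve to the upper one, and *descending* otherwise. These are the two signs of double points.

Following [OS], a *twisted surface of contact* is a compact surface immersed in B, with boundary in the branch locus and branch direction pointing inward. It must have at least one corner. All corners have angles π/2 + 2πn, n ≥ 0, and lie at double points of one sign. (Zannad lists only n = 0. Lemma 2.3 of [OS] states that this does not affect existence; we do not use that lemma.)

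**Theorem A.** If B has no twisted surface of contact, then B fully carries a lamination.

With this definition, Theorem A answers Zannad's question. It contains his theorem, because the boundary of a twisted surface of contact contains a twisted curve. Its hypothesis is strictly weaker (see the end of §4).

A *rational connection*, defined in §1, assigns a rational piecewise linear interval map to each edge of a triangulation of B. It is *positive* if the composite around every triangle is ≥ id, and *negative* if every such composite is ≤ id.

**Theorem B.** If B has both a positive and a negative rational connection, then B fully carries a lamination. For compact B, the converse also holds.

**Theorem C.** There is an algorithm that decides whether a compact B fully carries a lamination.

No essentiality or tightness is assumed. We make no claim in the non-coorientable case.

**Sources of ideas.** Section 2 is a discrete analogue of the passage from contact pairs to plane fields [ET, CF, Ma]. Section 3 extends Li's method to infinite splittings, with a monotonicity argument inspired by [BI]. Section 4 uses the weights of [OS]. Section 5 follows the outline of the Eliashberg–Thurston theorem [ET, Bo, KR]. The algorithm runs two searches in parallel, as in [AL].

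## 1. Connections

The coorientation orients B. Fix a fine, locally finite triangulation with the branch locus as a subcomplex. The star of a vertex v is a union of r_v ≤ 3 smooth disks, the *sheets* at v, numbered from the bottom. Each simplex containing v lies in a set of consecutive sheets. The sides of a triangle are oriented so that it lies on their left.

Suppose that sheet j at v is given a nonempty linear order Y_{v,j}. Write Y_v^σ for the ordered sum over the sheets containing the simplex σ.

An *order connection* consists of such orders and of isomorphisms g_e: Y_v^e → Y_w^e, one for each oriented edge e = vw. Reversing e inverts g_e, and g_e carries Y_v^f onto Y_w^f for each triangle f containing e. The *curvature* κ_f is the composite around f, read at any vertex of f. The connection is *flat* if every κ_f is the identity.

**Lemma 1.** B fully carries a lamination if and only if it has a flat order connection. The lamination can then be chosen with totally disconnected transversals.

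*Proof.* Given a lamination, let Y_{v,j} be its set of plaques over the sheet.

Conversely, keep countably many orbits of a flat connection, meeting every Y_{v,j}. Choose a countable invariant family of initial segments that separates points and separates sheets. Pass to the Stone spaces of the Boolean algebras they generate. This gives a flat connection on compact, metrizable, totally disconnected ordered sets. Embed these in order in the fibres of N(B) over the vertices, and interpolate over edges and triangles. ∎

A *rational map* is an increasing homeomorphism of compact intervals with finitely many affine pieces ax + b, where a, b ∈ ℚ. Rational maps are closed under composition, inversion, max and min. They preserve rationality of points. **Two rational maps that agree at an irrational point agree near it.**

Put θ = √2. Every increasing bijection between finite subsets of θ + ℚ extends to a rational map.

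Let X_v = [θ, θ + r_v], and give sheet j the interval [θ + j − 1, θ + j]. Let X_v^σ be the union of the intervals of the sheets containing σ. A *rational connection* is a family of rational maps g_e: X_v^e → X_w^e satisfying the same conditions as above. Positivity and negativity do not depend on the vertex at which κ_f is read.

Reversing the orientation of B exchanges positive and negative. Reversing both this orientation and all fibres preserves them. We call the latter symmetry *reflection*.

## 2. Interleaving the fibres

### 2.1 Refining a pair

A *pair* (g,h) consists of a positive rational connection g and a negative one h. A pair (g′,h′) *refines* it if, for all e and x, the sequence

g_e(x), g′_e(x), h′_e(x), h_e(x)

is monotone.

Let e be a side of f starting at v, and let κ be the curvature of g read at v. On X_v^f, put

b_max = max(κ⁻¹, min(id, g_e⁻¹h_e)).

For any rational b with b_max ≤ b ≤ id, replacing g_e by g_e b on X_v^f gives a refinement. Indeed, κb ≥ id, and curvatures on the other side of e can only increase. Call this a *push*. There are symmetric pushes for h.

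**Lemma 2.** For each f, every pair has a refinement in which both curvatures on f are trivial.

*Proof.* Push with b_max along the three sides in turn. Fixed points of κ remain fixed. After the push along e, every non-fixed point x satisfies g_e(x) ≤ h_e(x).

If κ(x) > x at the end, this inequality holds at all three steps of the path from x. Then κ(x) is at most the value at x of the curvature of h, which is at most x. This is a contradiction. Now treat h symmetrically. ∎

Consider the following countable list of tasks.

- **(T1)** Given f, make both curvatures on f trivial.
- **(T2)** Given e and a rational x, make g_e = h_e near x.
- **(T3)** Given an interval J with rational ends, edges e_0,…,e_m, rational maps q_i from J into the domain of g_{e_i}, and y ∈ ℚ, arrange the following for every t ∈ J. Either g_{e_0}(q_0t) < y, or g_{e_i}(q_it) = h_{e_i}(q_it) for some i. We also include the version with "> y".

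Starting from a given pair, construct successive refinements (gⁿ,hⁿ). Visit each task infinitely often, and accomplish it whenever some refinement does so.

### 2.2 Marks, gaps and patches

Call the points of X_v the *marks* of v. For e = vw and x ∈ X_v^e, put F_e(x) = lim gⁿ_e(x). Exactly one of the following holds:

- e is *tied* at x: gⁿ_e(x) = hⁿ_e(x) for large n;
- e is *rising* at x: gⁿ_e(x) < hⁿ_e(x) for all n;
- e is *falling* at x: gⁿ_e(x) > hⁿ_e(x) for all n.

Compare x with y ∈ X_w^e by the eventual lexicographic sign of

(gⁿ_e(x) − y, y − hⁿ_e(x)).

The reversed edge gives the same comparison. If e is tied at x, then x is identified with F_e(x). If e is rising, x is placed just below F_e(x) among the marks of w. If e is falling, x is placed just above it. We obtain a linear order M_e.

The three sides of a triangle f likewise give a linear order M_f on the marks in its three intervals X_v^f. To check transitivity on a triple, choose a large n at which (T1) holds for f. The comparison is then by gⁿ-level, with ties broken by reversed hⁿ-level.

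A *cut* of a linear order is a division into nonempty lower and upper parts. A *gap* at v is a cut of X_v. It is either a *lower gap* x⁻, immediately below a mark x, or an *upper gap* x⁺, immediately above one. Each gap belongs to one sheet.

A *passage* over e = vw is a cut of M_e. It joins a gap at v to a gap at w. A mark of w *enters* a gap G at v if it lies strictly between the two parts of G. If no mark of w enters G, there is just one passage over e at G, and we call it *clear for G*.

**Lemma 3.** Let e be an edge at v in the sheet of x⁻, and let y = F_e(x).

1. If e is tied at x, then x⁻ and y⁻ are joined by a passage clear for both.
2. If e is rising, they are joined by a passage clear for x⁻, and x enters y⁻.
3. If e is falling, x enters y⁺.

The reflected statements hold for upper gaps.

*Proof.* In the first two cases, let y′ < y. For large n we have min(gⁿ_e,hⁿ_e)(x) > y′. By continuity this also holds at some x′ < x, and it persists under refinement. So y′ lies below x′ and does not enter x⁻. In the tied case, apply the same argument to the reversed edge. The remaining assertions follow from the definition of the order. ∎

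A *patch* is a class of gaps connected by tied passages. We regard it as a 2-complex, filling in each triangle whose three marks are identified. A *boundary edge* of a patch consists of one of its gaps and an untied edge in the sheet of that gap. A finite, simply connected patch without boundary edges is a sphere.

A *trap* is a finite, simply connected patch of lower gaps that has boundary edges, all of them falling. The reflection of such a patch is also called a trap. A *bubble* is a finite, simply connected patch that no mark enters.

**Lemma 4.** If x⁻ belongs to a trap, then x⁻ and all gaps sufficiently close below it belong to bubbles. The reflected statement also holds.

*Proof.* Let S be the trap, with marks x_s for s ∈ S.

**Step 1. For large n, gⁿ = hⁿ near the marks on all tied edges of S.**

The x_s are all irrational or all rational. In the first case the assertion is immediate. In the second, no x_s is an end of a sheet interval. Take n so large that (g,h) = (gⁿ,hⁿ) agree at the marks on all tied edges of S. By (T2), it suffices to find a refinement that agrees near those marks.

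First work just above the marks. Using right derivatives, regard log(g′_e/h′_e) as a flow across each tied edge from left to right. The net outflow from a triangle of S is at least log κ′ ≥ 0, where κ is its g-curvature.

Treat everything outside the triangles of S as a single node, and decompose the flow into paths and cycles. From each triangle we can then select paths to the outside node of total weight log κ′. Together these paths use at most the given flow on each edge. All weights can be taken in log ℚ_{>0}.

Push along each path in turn. For a path of weight a, use b = max(b_max,b_0) at each edge. Here b_0 ≤ id is supported just above the mark and has right derivative exp(−a) there. The available curvature and flow are both at least a, so b has this derivative too. These pushes make the curvature germs of g trivial on S. Do the same for h.

Since S is simply connected, there are now rational linear coordinates z ∈ [0,ε] above the marks in which g is the identity on tied edges. On a tied edge from s to s′, h is multiplication by λ_s/λ_{s′}, for suitable rational λ_s ∈ (0,1). Put

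k_s(z) = max(λ_s z, 2z − ε).

Let K_v equal the appropriate k_s on these intervals and the identity elsewhere. Replace each g_e by K_w⁻¹g_eK_v. This conjugates the curvatures.

If ρ = λ_s/λ_{s′} ≤ 1, then k_{s′}(ρz) ≤ k_s(z) ≤ k_{s′}(z). So on tied edges the new map lies between g and h, and equals h near z = 0. On boundary edges it decreases, and it stays above h if ε is small. Thus we have a refinement.

Below the marks, use the negatives of the logarithms. Let z measure distance below the mark, take all λ_s > 1, and use k_s(z) = min(λ_s z, (z + ε)/2). The same argument completes Step 1.

**Step 2. Sliding S.**

Fix a large n_0. By Step 1 and simple connectivity, we can choose an interval J with rational ends, an interior point t_0, and rational maps q_s on J with q_s(t_0) = x_s, such that:

- on tied edges, both connections at stage n_0 equal q_{s′}q_s⁻¹ wherever they are defined in q_s(J);
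- on each boundary edge, h < g throughout q_s(J) at stage n_0;
- the intervals q_s(J) at each vertex are disjoint, and contain no end of a sheet interval except possibly x_s.

Extend each q_s affinely beyond J. Fix a rational homeomorphism β ≤ id of J and a point t_1 with β(t_0) < t_1 < t_0. For (g,h) = (gⁿ,hⁿ), n ≥ n_0, put

k = max(β, q_s⁻¹g_e⁻¹h_eq_s),

where the maximum runs over all boundary edges (s,e). This is a rational homeomorphism of J with k ≤ id.

Let K_{f,v} equal q_skq_s⁻¹ on q_s(J) whenever x_s is interior to X_v^f, and the identity elsewhere. On X_v^f, replace g_e by K_{f,w}⁻¹g_eK_{f,v}.

The two factors cancel on tied edges of S. The only effect is therefore to replace g_eq_s by g_eq_sk on each boundary edge. Changes made from opposite ends of an edge do not overlap, because they occur where g − h has opposite signs at stage n_0. So the new connection is well defined, its curvatures are conjugate to the old ones, and it gives a refinement. At every t ∈ J, either k(t) = β(t), or the new pair agrees at q_s(t) on some boundary edge.

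Suppose that F_e(q_st_1) < y < F_e(x_s) for some boundary edge and some rational y. For every large n, this refinement accomplishes (T3) for y, on a fixed interval about t_0 on which β < t_1. That task is therefore accomplished at some stage. No boundary edge is tied at its mark, so gⁿ_e(x_s) < y at that stage. Since e is falling, this contradicts F_e(x_s) > y.

Hence F_e is constant on [q_st_1,x_s]. No mark in (q_st_1,x_s] is tied along e, because F_e takes strictly smaller values below a tied mark. All these marks are thus falling, and they enter the same gap F_e(x_s)⁺. No mark from the other end of e lies between two of them. The gaps between them therefore form parallel copies of S that no mark enters. ∎

## 3. From the interleaving to a lamination

### 3.1 The equations

An *enlargement* is a family of linear orders Ω_f ⊃ M_f with the same endpoints. For a gap G at a vertex of f, let Ω_f(G) be the set of points lying in G.

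A passage p over an oriented edge e = vw determines a triangle on each side. Let L_p and R_p be the sets of points lying in p in the left and right triangles. These sets may be empty, but each has a lowest and a highest cut of Ω_f lying in p.

On the left of e, Ω_f(G) is the ordered union of the sets L_p at G and the marks of w entering G. So isomorphisms φ_p: L_p → R_p, together with the identity on the marks of v and w, define a *transfer* across e.

**Proposition 5.** There are an enlargement and isomorphisms φ_p for which the composite of the transfers around every gap is the identity.

This proves the first assertion of Theorem B, as follows. Let Y_{v,j} be the set of cuts of Ω_f lying in gaps of sheet j, where f is any triangle of that sheet. The transfers make this independent of f. At each vertex of f, Y_v^f is then the set of all cuts of Ω_f. These identifications agree across edges, so they define a flat order connection. Apply Lemma 1.

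We use two conventions in proving the proposition.

To *complete* an enlargement is to add one point in every cut. Isomorphisms already constructed extend canonically, and equations between them remain true.

To *iterate* an extension step is to well-order all present demands and meet them by transfinite induction, taking unions at limits. We repeat this countably many times and take the union.

### 3.2 Exits

Choose for each gap an *exit*, a passage clear for that gap and oriented away from it. For a patch of lower gaps, use the first applicable rule below. Use the reflected rules for upper gaps.

1. If there is a rising boundary edge, use its passage as one exit.
2. If the patch is infinite, orient a spanning tree toward one of its ends.
3. If the patch is not simply connected, orient an embedded cycle that is essential in it.
4. If the patch is a trap, use one boundary passage as an exit. It is clear by Lemma 4.
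5. If the patch is a sphere, choose one gap to have no exit.

In each case, direct all remaining gaps toward those already treated, along a forest of tied passages. In case 5 the equation at the exceptional gap follows from the others, since the patch is a sphere.

A mark enters the target of every untied exit. Consequently distinct gaps have distinct exits, and no untied exit leads into a bubble.

Call a gap, and its exit, *periodic* if following exits leads back to it. We have two facts.

- **(E1)** Gaps in bubbles are not periodic.
- **(E2)** The exit of an upper gap outside the traps leads to an upper gap outside the traps. The same holds for lower gaps.

Each periodic cycle therefore consists entirely of lower gaps or entirely of upper gaps.

Let p be the exit of G. Because p is clear, the equation at G reads

φ_p = composite of the transfers across the other edges at G.  (1)

Every exit leading into G is crossed from its left to its right in this composite. Thus no inverse of an exit map occurs in (1).

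### 3.3 Passages other than periodic exits

First treat passages that are not exits. A partial order isomorphism L_p → R_p extends to any given point after inserting a suitable point on the other side. Iterating in both directions makes all these maps isomorphisms.

Next treat nonperiodic exits. Start with empty partial isomorphisms φ_p, and maintain this condition: whenever φ_p(t) is defined, the right side of (1) is defined at t and has the same value.

Suppose that we wish to define φ_p(t). Complete the enlargement, so that all L_q and R_q are complete linear orders.

For each nonperiodic exit q, consider the nondecreasing maps ψ_q: L_q → R_q with the following property. For every s in the domain of φ_q, the point ψ_q(u) is less than, equal to, or greater than φ_q(s) according as u is less than, equal to, or greater than s. The permitted values at u form a nonempty closed interval. These maps therefore form a nonempty complete lattice.

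The right sides of (1) define a monotone self-map of the product of these lattices. The required comparisons are preserved at each transfer, by the condition we maintain. The Knaster–Tarski theorem gives a fixed point (ψ_q).

Add the pair (t,ψ_p(t)) to φ_p. Evaluating (1) at t uses finitely many pairs (u,ψ_q(u)) for exits q leading into G. Add these too, and continue recursively.

Since p is nonperiodic, the exits upstream of it form a tree, and each is reached at most once. So each φ_q gains at most one pair and remains a partial order isomorphism. The maintained condition still holds.

Exchanging left and right extends ranges in the same way. Iteration solves (1) at every nonperiodic gap.

### 3.4 Periodic exits

Consider a periodic cycle, which by reflection we may take to consist of lower gaps. Let φ: L → R be the unknown map at one of its exits. Substituting (1) around the cycle leaves a single equation, of the following form.

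Transport around the left and right sides of the cycle gives embeddings l: L → L and r: R → R with convex images. We require

φl = rφ.

In addition, φ must be a prescribed isomorphism from the part below l(L) to the part below r(R), and likewise for the parts above.

These conditions determine φ outside the *cores*

L_∞ = ⋂ lⁿ(L),  R_∞ = ⋂ rⁿ(R).

They match the parts below the cores and the parts above them. It remains to conjugate l on L_∞ to r on R_∞.

**Lemma 6.** Let c be an r-invariant cut in R. Suppose one of the following holds.

(a) There is no least point above c, and r moves points arbitrarily close above c.

(b) The cycle comes from rule 3, and c is the top cut of R.

Then we can enlarge Ω, extending all maps and equations of §3.3, so that c contains an increasing r-orbit. The same holds with a decreasing orbit.

*Proof.* Take one copy of f for each cut of Ω_f. Glue sides using the maps of §3.3, leave the periodic exits unglued, and cut off the corners at periodic gaps. The result is a surface, and c determines a boundary circle α. Let Δ be the component containing α. We claim that Δ is not a disk.

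Suppose that it is. Its interior vertices lie in nonperiodic gaps, none in a sphere patch. Following exits from an interior vertex stays in Δ and never repeats a gap. The route must therefore reach ∂Δ, where the gaps are lower. By (E2), **every upper gap occurring in Δ belongs to a trap.**

In case (a), we transport the points just above c over Δ. Consider a cut of Δ with no least point above it, and a vertex of its triangle. Either the points just above the cut lie in the same gap at that vertex, or the cut is the top of an upper gap. In the latter case they are marks of that vertex or lie in bubbles, by Lemma 4.

By (E1), the transfers across interior edges are defined on these points, and have trivial composite around interior vertices. They also preserve the property of having no least point above the cut. Since Δ is a finite disk, r is the identity just above c. This contradicts (a).

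In case (b), let S be the patch containing the cycle. Consider a triangle of Δ whose cut is immediately below a mark x, with x⁻ ∈ S. An untied side at x would be falling. Its other end would be an upper gap entered by x, hence not in a trap. This is impossible, so the triangle belongs to S. Its neighbours have the same property. Starting at ∂Δ, we find that Δ maps into S, contradicting essentiality of the cycle.

Thus α is nontrivial in the free group π_1(Δ). Choose a left order on this group, with α positive or negative as desired. Insert a copy of the group in every cut belonging to Δ, and extend the transfers by path lifting in the universal cover. The equations remain true, and α gives the required orbit. ∎

We now construct the conjugacies for all cycles simultaneously, in two phases. At each stage, φ is an increasing conjugacy between invariant subsets D ⊂ L_∞ and D′ ⊂ R_∞. For t ∈ L_∞ ∖ D, let c be the highest cut in R_∞ that divides D′ as t divides D. Here we include the cuts at the two ends of the core.

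**Phase 1: moved points.** In this phase D contains only moved points. Let t be another moved point.

If t and l(t) divide D differently, then all the points lⁿ(t) divide it differently. Complete the enlargement and set φ(lⁿt) = rⁿc for n ∈ ℤ.

Otherwise c is invariant, and Lemma 6 applies:

- If D′ has points above c, they give (a).
- If it has none, c is the top of the core. If the cycle has a rising exit, its entering mark gives a point of R above r(R). The orbit of this point decreases to c, giving (a).
- In the remaining case all exits of the cycle are tied, and (b) holds.

Insert an orbit of the same direction as that of t, and match the two orbits. Iterating in both directions matches all moved points of all cores.

**Phase 2: the remaining points.** From now on we enlarge only by completing. If t is fixed, then c is invariant, so we complete and set φ(t) = c.

Completion may create new moved points. However, an older moved point lies between any moved cut and its image. By induction, every moved orbit interleaves with an orbit matched in Phase 1. The first case of Phase 1 therefore handles it.

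Iteration gives conjugacies of the entire cores. This proves Proposition 5. ∎

## 4. Proof of Theorem A

Fix a finite set 𝒯 of triangles. Assuming that there is no twisted surface of contact with ascending corners, we construct a rational connection that is positive on 𝒯.

### 4.1 A linear system

Orient each branch edge so that its single adjacent triangle is on the left and the other two are on the right. We seek integers τ_e, antisymmetric in the oriented edge e. We also seek an integer *height* for each branch curve at each vertex through which it passes. They must satisfy:

- **(L1)** The sum of τ_e around each f ∈ 𝒯 is nonnegative.
- **(L2)** Along a branch edge e with initial height a and final height a′, we have a′ − a − τ_e ≥ 0.
- **(L3)** At an ascending double point, the heights a of the lower curve and b of the upper curve satisfy b − a ≥ 1.

Only the finitely many conditions on 𝒯 and its faces matter. The others can be met afterwards by choosing the remaining heights and then the remaining τ_e.

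Suppose the finite system has no solution. Farkas' lemma gives nonnegative integer multipliers w_f, s_e, c_p for (L1), (L2), (L3), with some c_p > 0, for which the left sides sum to zero. Extend the multipliers by zero. Comparing coefficients gives the following.

- The weights w agree across nonbranch edges.
- At a branch edge, the left weight is the sum of the two right weights and s_e.
- The value of s is constant along branch curves except at double points. At a double point p, each edge bordering the sink quadrant has s larger by c_p than the opposite edge.

Stack w_f copies of each triangle. At a branch edge, continue the bottom copies to the lower triangle and the top copies to the upper one. Leave the middle s_e copies as boundary.

Near a double point p, number the copies over the sink quadrant from the bottom. A circuit through the middle sheet shifts this number by c_p. Circuits through the other sheets do not shift it. The copies near p therefore form disks, half-disks, and c_p corners with angles π/2 + 2πn.

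Some component of the resulting surface is a twisted surface of contact with ascending corners. This is a contradiction. So the system has a rational solution, and hence an integer one.

### 4.2 Building the connection

Let I = [θ,θ + 1] and c = θ + 1/2. Choose a rational homeomorphism T ≥ id of I with Tc > c, and a point m with T⁻¹c < m < c. Choose rational maps

- d: I → [θ,c], with d ≤ id and d = id below m;
- u: I → [c,θ + 1], with u ≥ id and u = id above Tm.

For a ∈ ℤ, put d_a = TᵃdT⁻ᵃ and u_a = TᵃuT⁻ᵃ. Their images and the intervals on which they are the identity show that:

1. d_a and u_a are nondecreasing in a.
2. If b > a, then d_bd_a = d_a, u_au_b = u_b and u_ad_b = d_bu_a.
3. For all a and b, we have d_a ≥ d_bd_a, u_au_b ≥ u_b and u_ad_b ≥ d_bu_a.

For the last inequality when b ≤ a, note that u_ad_b ≥ Tᵃc ≥ Tᵇc ≥ d_bu_a.

A *chart* is a rational map from I onto an interval. For charts χ, χ′ onto adjacent intervals, define χ ∗_a χ′ by

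(χ ∗_a χ′)d_a = χ,  (χ ∗_a χ′)u_a = χ′.

We assign a chart onto X_v^σ to each simplex σ at v. A simplex lying only in sheet j gets ι_j(x) = x + j − 1. A simplex lying in exactly the sheets j and j + 1 gets ι_j ∗_a ι_{j+1}, where a is the height of the branch curve between them.

At a double point with lower height a and upper height b, there are two charts for the sink quadrant:

χ_lo = ι_1 ∗_a (ι_2 ∗_b ι_3),  χ_up = (ι_1 ∗_a ι_2) ∗_b ι_3.

Give χ_up to the upper branch edge bordering that quadrant, and χ_lo to its other simplices. The map χ_lo⁻¹χ_up sends d_bd_ax, d_bu_ax and u_bx to d_ax, u_ad_bx and u_au_bx, respectively. Hence χ_up ≥ χ_lo, with equality when b > a.

On a nonbranch edge, let g_e be T^{τ_e} in the charts at its ends. On a branch edge, use this definition separately in the charts of each of its two right triangles.

In the charts of the branch edge itself, g_e then sends d_ax to d_{a′}T^{τ_e}x. By (L2) and property 1, this is at least T^{τ_e}d_ax. The same holds for u. So g_e ≥ T^{τ_e} in those charts.

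In going around a triangle, a change of chart occurs only in a sink quadrant. At a descending point it is χ_lo⁻¹χ_up ≥ id. At an ascending point it is trivial, by (L3). Now (L1) shows that g is positive on 𝒯.

### 4.3 Conclusion

Reversing the orientation gives a connection negative on 𝒯, since descending twisted surfaces are also excluded. For compact B, take 𝒯 to contain all triangles and apply the first part of Theorem B.

For noncompact B, puncture every triangle outside 𝒯 and triangulate the resulting half-open annuli. Both connections extend flatly over these annuli. The punctured branched surface therefore fully carries a lamination. This gives an order connection on B that is flat on 𝒯.

An ultraproduct over an exhaustion by such sets 𝒯 is a flat order connection on B. Lemma 1 finishes the proof. ∎

**The improvement is strict.** A twisted surface of contact supplies multipliers as in §4.1, so it makes the linear system infeasible. If B has a positive transverse measure, the measured heights of the cusps solve the system for both orientations. Such a B has no twisted surface of contact. Yet it has a twisted curve as soon as one branch curve crosses itself.

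## 5. The converse in Theorem B

Let B be compact, and let λ be a fully carried lamination with totally disconnected transversals. A *block* is a nonempty clopen interval in the ordered set of plaques over a triangle. Paths in leaves are taken in the dual graph. Two compact leaves are *parallel* if they cobound a product made of fibre segments.

### 5.1 Minimal sets

**Lemma 7.** There are finitely many minimal sets, up to parallelism of compact leaves.

*Proof.* Take finitely many minimal sets, no two of them parallel compact leaves. Suppose that one of them contains the top plaque of their union over no triangle.

Consider consecutive plaques of the union, with the lower one in this minimal set and the upper one in another. Such pairs exist, and by compactness there are finitely many. A pair cannot separate across an edge, since its lower member would become a top plaque. The pairs therefore sweep out two parallel compact leaves, a contradiction.

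So the number of minimal sets chosen is at most the number of triangles. ∎

Call a minimal set *exceptional* if it is not a compact leaf. Call an exceptional minimal set Λ *good* if some leaf contains an essential simple loop α with the following property. There are other plaques of Λ, arbitrarily near the base plaque, from which the lift of α is either not closed or is closed and essential.

**Lemma 8.** We may choose λ so that every exceptional minimal set is good.

*Proof.* Suppose Λ is not good. Every simple loop has trivial holonomy in Λ: essential ones by assumption, and inessential ones by Reeb stability. Hence Λ has no holonomy.

*An invariant measure.* No block of Λ can be carried by holonomy into a proper sub-block of itself. Otherwise the orbit of an endpoint would converge to a fixed point with nontrivial holonomy.

Let J_k be blocks of Λ shrinking to a point. Let n_k(J) be the least number of blocks covering J that can each be carried into J_k. This number is finite by minimality. It is holonomy invariant, and additive up to an error of 1 on adjacent blocks.

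Moreover n_k(J) → ∞. Otherwise some fixed block could be carried into every J_k, and then by minimality into a proper sub-block of itself.

By minimality, the ratios n_k(J)/n_k(J_0) are bounded above and away from zero. Their ultralimit is an invariant measure μ of full support on Λ. It has no atoms, since the leaves are noncompact.

*A neighbourhood of Λ.* Pairs of consecutive plaques of Λ glue together to form a surface. Its boundary consists of the finitely many sides where a pair separates. No component is closed. Thus the union 𝒲 of its noncompact components contains all but finitely many pairs.

Adding the corresponding fibre segments to Λ gives a compact connected fibred neighbourhood

N = Λ ∪ (𝒲 × [0,1]),

with horizontal boundary in Λ. Whenever a component of ∂N consists of one vertical annulus and two horizontal disks, cap it abstractly with D² × [0,1]. Call the result N̂.

*The leaves of Λ are planes.* Suppose α is an essential simple loop in a leaf. Since Λ is not good, its nearby lifts α_t bound disks D_t. Consider these on a side from which Λ accumulates. By Reeb stability, nearby disks are parallel along the fibres.

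Disks at consecutive levels t, t′ are also parallel in N̂. To see this, note that the two loops lie on a component W of 𝒲. The loop cuts W into a compact part W_0 and a noncompact part, so both disks contain W_0. Every other boundary circle of W_0 bounds a disk in D_t and a disk in D_{t′}. These disks contain no noncompact component of 𝒲, so they are horizontal boundary components of N. The corresponding annulus has therefore been capped.

Thus all the D_t are obtained from one of them by sliding along vertical lines in N̂. By invariance, the sliding segments have bounded μ-length. Each full fibre of N has μ-length bounded below, so the segments cross boundedly many fibres and caps. The disks consequently converge to a disk in the original leaf bounded by α. This is a contradiction.

*Replacing Λ.* Each horizontal boundary component of N is now a compact subsurface of a plane with no bounded complementary component. It is therefore a disk, and N̂ is closed.

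The periods of μ on N̂ are not discrete. Otherwise μ would integrate to a circle-valued map that is constant on leaves but nonconstant on Λ, contradicting minimality. Hence b_1(N̂) ≥ 2.

The measure μ gives a positive solution of the branch equations of N, so there is also a positive even integer solution. This gives a closed surface Σ ⊂ N, transverse to the fibres and meeting them all, which we may take to contain ∂_hN.

The surface Σ cuts N̂ into products. Its components are thus fibres of a fibration over the circle, and they are not spheres, since b_1 ≥ 2. So Σ cuts N into products F × [0,1] with F of positive genus.

Thicken the isolated leaves of λ and the boundary leaves of Λ into Cantor families of parallel copies. This creates no exceptional minimal set. Now λ meets each fibre of ∂_vN in a Cantor set.

The order automorphism group of a Cantor set is Aut(ℚ,<), acting on its complementary intervals. For γ in this group, put

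a(x) = max(x + 1, γ⁻¹(x + 1)).

Both a and γa move every point up by at least 1. They are therefore conjugate, by matching fundamental domains. So γ is a commutator of a with another element.

Since F has a handle, the boundary holonomies extend over F × [0,1], with such an a as one of the holonomies. Every interior leaf then accumulates on Σ. Leave the pieces with F closed empty.

Replace λ ∩ N by Σ and these extensions. The result is fully carried by B and has fewer exceptional minimal sets. Lemma 7 and induction finish the proof. ∎

Each parallel class of compact leaves is closed. Delete all leaves strictly between its two extreme members, or double the leaf if there is only one. Now there are finitely many minimal sets, and every compact leaf is isolated on at least one side.

### 5.2 Absorbers

An *absorber* is a sequence of disjoint blocks J_0,…,J_{m−1} along a simple closed dual path. Each J_i is carried onto J_{i+1} for i < m − 1. The last block is carried onto a sub-block J′ of J_0 containing neither endpoint of J_0.

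We create an absorber at every minimal set other than an isolated compact leaf.

We use the following Denjoy blow-up. Given an essential loop in a noncompact leaf, left-order the free fundamental group of that leaf. Replace each plaque by the compact ordered space of initial segments of the group, with the natural holonomy action. The loop then moves a clopen cut, in whichever direction we choose.

For a good minimal set, take its loop α in a leaf ℓ. Suppose the nearby lifts in the definition lie above ℓ; the other case is symmetric. By reversing α or blowing up a nearby leaf, obtain a clopen cut close above ℓ that α moves down. Blow up ℓ to obtain a lower clopen cut that α moves up. The block between these cuts gives an absorber.

Next let ℓ be a compact leaf, accumulated from above, say. There are no nearby compact leaves on that side. So some nonseparating simple generator α of π_1(ℓ), suitably oriented, moves clopen cuts down arbitrarily close above ℓ.

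Replace ℓ by a *slab*: a lamination of ℓ × [0,1] with transversal ℤ ∪ {±∞}. Its holonomy is translation by an integer cocycle with value 1 on α. This supplies a lower cut that moves up, and hence an absorber. Replace isolated compact leaves by slabs with zero cocycle.

Choose the absorbers thin enough to be mutually disjoint. Every noncompact leaf of the previous lamination accumulates on a minimal set, so it passes between the corresponding ℓ and the outer cut. Consequently every leaf in the closure of the complement of the slabs meets an absorber.

### 5.3 The rational connections

Let U_k be the clopen set of plaques at dual distance at most k from an absorber. By compactness, some U_n contains everything outside the slabs.

Partition U_0 into the absorber blocks. Inductively partition U_k ∖ U_{k−1}, for k ≤ n, into finitely many blocks, each carried across one side into a single block of the preceding level.

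Call the ends of these blocks, of the blocks J′, and of the slabs *break points*. They determine finitely many cuts over each vertex. Place these cuts in order in X_v, with the divisions between sheets at their standard positions.

Use points of θ + ℚ for all cuts not interior to slabs. Identify each slab interval with I by a rational map, and place its cut between j and j + 1 at Tʲc. Here I, T and c are as in §4.2.

Define g_e on slabs by the power of T given by the cocycle. Elsewhere choose any rational maps matching the break points of the triangles adjacent to e. The curvature is then trivial on slabs, and preserves the interval of every block.

By changing one side of a triangle on the interval of a block, we can prescribe the curvature there to be any rational homeomorphism. The only other curvature affected is on the adjacent interval across that side.

Work from level n down to level 1, making the curvature trivial on each block by changing its chosen side. These changes preserve the ends of all partition blocks, and the image of each J_{m−1}. Afterwards all curvature is supported in the absorbers.

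For each absorber, let v be the common vertex of the entry and exit sides of J_0. At v, choose a rational homeomorphism k ≥ id of J_0 with

k(min J′) ≥ max J′.

Change the exit side so that the curvature on J_0 is k. Then make the curvature trivial on J_1,…,J_{m−1} in turn.

The last change affects the entry side of J_0 only on J′. The final curvature on J_0 is therefore βk or kβ, with β supported in J′. If k(x) is interior to J′, then x < min J′. Thus βk ≥ id, and its conjugate kβ is also ≥ id.

This gives a positive rational connection. Using k⁻¹ instead gives a negative one. Theorem B is proved. ∎

## 6. Proof of Theorem C

The input is a finite triangulation of B with its orientation and ordered sheets. Run two searches in parallel.

The first enumerates pairs of rational connections, and checks whether one is positive and the other negative. Each check is a finite computation in ℚ(√2). By Theorem B, this search succeeds exactly when B fully carries a lamination.

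For the second, note that flat order connections are the models of a single first-order sentence computable from the triangulation. Search for a refutation of that sentence. By Lemma 1 and Gödel's completeness theorem, this succeeds exactly when B does not fully carry a lamination.

Exactly one search terminates. ∎
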